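\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,fullpage}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathscr O}
\newcommand{\dd}{\mathrm d}
\newcommand{\cut}{\mathrm{cut}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\title[Bohr--Sommerfeld rules for the Bloch--Torrey operator]{Bohr--Sommerfeld rules for the two-dimensional Bloch--Torrey operator at macroscopic energies}
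\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The operator $-h^2\Delta+e^{i\alpha}V$, $0<\alpha<\pi$, is studied on a bounded planar domain with Dirichlet or Neumann conditions. The choice $V=x_1$ gives the Bloch--Torrey operator. For analytic non-degenerate data, all eigenvalues within a small $h$-independent distance of the line $e^{i\alpha}\R$ are determined. Their number is of order $h^{-2}$. They obey a Bohr--Sommerfeld rule with two quantum numbers, valid to all orders in the Dirichlet case, and a complex Weyl law. No integrability is assumed. The proof constructs invariant tori of the complexified billiard, uniformly up to glancing, and reads the quantization condition on a complex cylinder.
\end{abstract}

\maketitle

\section{Introduction}

Consider a bounded connected open set $\Omega\subset\R^2$ with smooth boundary, a real function $V\in\mathscr C^\infty(\overline\Omega)$ and an angle $\alpha\in(0,\pi)$. This article is about the operator
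\begin{equation}\label{operator}
\mathscr L_{h,\alpha}=-h^2\Delta+e^{i\alpha}V
\end{equation}
in $L^2(\Omega)$, with Dirichlet or Neumann conditions, as $h\to0$. Its resolvent is compact and its eigenvalues lie in the half-strip $[0,+\infty)+e^{i\alpha}V(\overline\Omega)$. We want to find all of them in a neighborhood of the short side of this half-strip that does not shrink with $h$.

Throughout, $0<z_1<z_2<\cdots$ are the absolute values of the zeros of $\mathsf{Ai}$ in the Dirichlet case, and of $\mathsf{Ai}'$ in the Neumann case.

\subsection{Motivations}
For $\alpha=\frac\pi2$, the operator \eqref{operator} governs the magnetization in diffusion magnetic resonance \cite{SHD91,GH18} and the stability of the normal state of a superconductor carrying a current \cite{A08}. On an interval, with $V=x$, its spectrum is known at energies of order one: it accumulates on a Y-shaped graph, along which it obeys Bohr--Sommerfeld rules \cite{Sh04}.

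For general planar domains, the available results concern regions that shrink as $h\to0$. Almog and Henry \cite{AH16}, and Almog, Grebenkov and Helffer \cite{AGH19}, found the left margin of the spectrum, which is of order $h^{2/3}$. Grebenkov and Helffer \cite{GH18} built quasimodes with fixed quantum numbers. H\'erau, Krej\v ci\v r\'\i k and Raymond used a complex dilation to extend the selfadjoint asymptotics of \cite{CKPRS22} as follows.

\begin{theorem}[\cite{HKR24}]\label{thm.HKR}
Take $V=x_1$, Dirichlet conditions and $\alpha\in\left[0,\frac{3\pi}5\right)$. Suppose that $\min_{\overline\Omega}x_1=0$ is attained at one point only, with curvature $\kappa_0>0$. If $R>0$ is not an odd multiple of $\sqrt{\kappa_0/2}$, then, for small $h$, the disk $D(h^{2/3}e^{2i\alpha/3}z_1,Rh)$ contains a fixed number of eigenvalues. They are simple, and the $n$-th one equals
\[
h^{\frac23}e^{2i\alpha/3}z_1+(2n-1)he^{i\alpha/2}\sqrt{\kappa_0/2}+o(h)\,.
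\]
\end{theorem}

Later works treat the localization of the corresponding eigenfunctions in a half-plane model \cite{AFHR25}, WKB expansions for $\alpha=0$ \cite{AFMR26}, and the leftmost eigenvalues created by critical points of $V$ \cite{ABM26}. Each of these results describes a bounded number of eigenvalues, whereas a region of fixed size should contain about $h^{-2}$. To our knowledge, even the limiting distribution of these eigenvalues has not been determined before, including for $V=x_1$ in a disk.

For operators without boundary, Melin and Sj\"ostrand \cite{MS03} discovered that analytic non-selfadjoint operators in dimension two may obey Bohr--Sommerfeld rules in a fixed region without being integrable. Sj\"ostrand \cite{Sj03} extended this to closed hyperbolic orbits. These are the results closest to ours, and the guiding idea below comes from them. They do not cover \eqref{operator}, whose eigenvalues are created by trajectories that hit the boundary at arbitrarily small angles. For transversal reflections between two analytic obstacles, resonances in logarithmic regions are described in \cite{I07}.

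\subsection{Heuristics}\label{sec.heur}
Fix $E\in\R$ and let $\Sigma=\{x\in\overline\Omega:V(x)=E\}$.

\begin{assumption}\label{ass}
The curve $\partial\Omega$ and the function $V$ are real-analytic near $\Sigma$, and $\nabla V\neq0$ on $\Sigma$. The critical points $A_1,\dots,A_J$ of $V|_{\partial\Omega}$ that lie in $\Sigma$ are non-degenerate. The case $J=0$ is allowed.
\end{assumption}

For $V=x_1$, the $A_j$ are the points of $\Sigma\cap\partial\Omega$ with a vertical tangent, and non-degeneracy means that the curvature does not vanish there.

Let $t$ be the distance to $\partial\Omega$ and $y$ the arc length from $A_j$. Then
\begin{equation}\label{eq.taylor}
V=E+V_1t+V_2y^2+\OO(t^2+|ty|+|y|^3)\,,\qquad V_1V_2\neq0\,.
\end{equation}
With principal branches, put
\[
\omega_1=\omega_{j,1}=(e^{i\alpha}V_1)^{\frac23}\,,\qquad\omega_2=\omega_{j,2}=(e^{i\alpha}V_2)^{\frac12}\,.
\]
The substitution $(t,y)\to(\omega_1^{-1/2}t,\omega_2^{-1/2}y)$ turns the leading part of $\mathscr L_{h,\alpha}-e^{i\alpha}E$ into
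\[
\omega_1(h^2D_t^2+t)+\omega_2(h^2D_y^2+y^2)\,,\qquad D=-i\partial\,.
\]
The eigenvalues of this model are $\omega_1a+\omega_2b$, with $a=h^{2/3}z_m$ and $b=(2n-1)h$. When $a$ and $b$ are small but independent of $h$, the neglected terms are far larger than the spacing of this lattice, so perturbation theory does not apply.

The classical system is a particle bouncing on $\{t=0\}$ while oscillating in $y$. Depending on the signs of $V_1$ and $V_2$, the argument of $\omega_2/\omega_1$ is $-\frac\alpha6$, $\frac{\pi-\alpha}6$, $-\frac\pi2-\frac\alpha6$ or $\frac{2\pi}3-\frac\alpha6$. Hence
\begin{equation}\label{eq.nonreal}
\omega_2/\omega_1\notin\R\,.
\end{equation}
The two motions therefore never resonate. One expects every invariant torus of the model to persist in the complex domain, and the tori with quantized actions to give the eigenvalues.

\subsection{The main result}

\begin{theorem}\label{thm.main}
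Let $\alpha\in(0,\pi)$ and let Assumption \ref{ass} hold. There exist $r,r_0>0$ and bounded real-analytic functions $F_{j,k}:(0,r_0)^2\to\C$, for $1\leq j\leq J$ and $k\geq0$, all independent of $h$, with the following properties. Each $F_{j,0}$ is bi-Lipschitz onto its image, and
\begin{equation}\label{eq.F0}
F_{j,0}(a,b)=\omega_{j,1}a+\omega_{j,2}b+\OO(a^2+b^2)\,.
\end{equation}
For $N\geq1$ and all $m,n\geq1$ with $h^{2/3}z_m<r_0$ and $(2n-1)h<r_0$, set
\[
\lambda^N_{j,m,n}(h)=e^{i\alpha}E+\sum_{k=0}^{N-1}h^{2k}F_{j,k}\big(h^{\frac23}z_m,(2n-1)h\big)\,.
\]
\begin{enumerate}[\rm(i)]
\item In the Dirichlet case, for every $N$ there are $C,h_0>0$ such that the following holds for $h<h_0$. Let $\mathcal U_h$ be the union of the closed disks with centers $\lambda^N_{j,m,n}(h)$ and radius $Ch^{2N}$. Then
\[
\mathrm{sp}(\mathscr L_{h,\alpha})\cap D(e^{i\alpha}E,r)\subset\mathcal U_h\,.
\]
In each connected component of $\mathcal U_h$ that meets $D(e^{i\alpha}E,r)$, the number of eigenvalues, counted with algebraic multiplicity, equals the number of triples $(j,m,n)$ whose disk lies in that component.
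\item In the Neumann case, the same holds with $N=1$ and radius $Ch^{4/3}$.
\end{enumerate}
In particular, for small $h$, the disk $D(e^{i\alpha}E,r)$ contains no spectrum if $J=0$, and only algebraically simple eigenvalues if $J=1$.
\end{theorem}

\begin{remark}~
\begin{enumerate}[\rm(i)]
\item The estimates are uniform as $m$ and $n$ range independently from $1$ to values of order $h^{-1}$. The number $e^{i\alpha}E+F_{j,0}(a,b)$ is the energy of a complex invariant torus with actions $\frac43a^{3/2}$ and $\pi b$. It is computed by a convergent iteration in Section \ref{sec.tori}.
\item In the geometry of Theorem \ref{thm.HKR}, the set $\Sigma$ is a single point, and analyticity is needed only near it. For fixed $m,n$ and every $\alpha\in(0,\pi)$ we obtain a simple eigenvalue
\[
h^{\frac23}e^{2i\alpha/3}z_m+(2n-1)he^{i\alpha/2}\sqrt{\kappa_0/2}+\OO(h^{\frac43})\,.
\]
\item Theorem \ref{thm.HKR} needs only a smooth boundary, while our proof uses analyticity throughout. The radius $r$ depends on $\Omega$, $V$, $E$ and $\alpha$. We make no claim about the spectrum deeper in the half-strip.
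\end{enumerate}
\end{remark}

\subsection{Consequences and extensions}
The first consequence is the limiting distribution of the eigenvalues.

\begin{corollary}[Complex Weyl law]\label{cor.weyl}
In the setting of Theorem \ref{thm.main}, let $f$ be continuous with compact support in $D(e^{i\alpha}E,r)$. For both boundary conditions, counting multiplicities,
\[
\lim_{h\to0}h^2\sum_{\lambda\in\mathrm{sp}(\mathscr L_{h,\alpha})}f(\lambda)=\frac1{2\pi}\sum_{j=1}^J\int_0^{r_0}\!\!\int_0^{r_0}f\big(e^{i\alpha}E+F_{j,0}(a,b)\big)\sqrt a\,\dd a\,\dd b\,.
\]
\end{corollary}

Indeed, by the theorem the eigenvalues may be replaced by the $\lambda^1_{j,m,n}(h)$. Since $z_m\sim(3\pi m/2)^{2/3}$, this gives a Riemann sum for the integral.

The limit measure is absolutely continuous. It fills $J$ curvilinear sectors whose sides are tangent to the directions $\omega_{j,1}$ and $\omega_{j,2}$. The usual Weyl law therefore fails: the image of the phase space volume under $|\xi|^2+e^{i\alpha}V(x)$ is supported on the entire half-strip.

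Next, suppose that Assumption \ref{ass} holds for every $E$. Covering the segment $e^{i\alpha}V(\overline\Omega)$ by finitely many of the disks in the theorem gives a global statement.

\begin{corollary}\label{cor.global}
Suppose that $\partial\Omega$ and $V$ are analytic, that $\nabla V\neq0$ on $\overline\Omega$, and that $V|_{\partial\Omega}$ is a Morse function. There is $c>0$ such that, for small $h$, every eigenvalue with $\dist(\lambda,e^{i\alpha}\R)<c$ is described by Theorem \ref{thm.main} at one of the finitely many critical values $E$ of $V|_{\partial\Omega}$.
\end{corollary}

For example, this gives the whole spectrum of $-h^2\Delta+ix_1$ in a fixed half-plane $\{\Re\lambda<c\}$ when $\Omega$ is a disk, an ellipse or an annulus.

\subsection{Organization and strategy}
Section \ref{sec.dilation} develops the dilation argument of \cite{HKR24} and reduces the problem to one operator on the half-plane for each $A_j$. A parameter $s\in[0,1]$ joins this operator to the separable model.

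The tori of the model degenerate both as $b\to0$ and as $a\to0$. We avoid the first degeneration by placing $y$ on a complex circle that surrounds the tangential turning points. Section \ref{sec.loc} justifies this: an eigenfunction is approximated by a Gaussian in $y$ times a polynomial of slow exponential growth.

The second degeneration is the glancing limit. In Section \ref{sec.tori} we rescale the time between two reflections and construct the tori uniformly as $a\to0$. Each torus provides holomorphic coordinates in which the operator is almost separated.

In Section \ref{sec.spec} we show that every eigenvalue satisfies the quantization condition, for all $s$. Existence and simplicity then follow by continuity from $s=0$.

\section{The analytic dilation}\label{sec.dilation}

We may assume $E=0$. We put $\beta=\alpha-\frac\pi2\in\left(-\frac\pi2,\frac\pi2\right)$.

\subsection{Sesquilinear forms}
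On $\Omega$, or on $\R^2_+=\{(t,y):t>0\}$, we shall meet operators
\begin{equation}\label{eq.class}
\mathscr P=-h^2\varrho^{-1}\mathrm{div}(\varrho\,\mathsf g\nabla)+U\,.
\end{equation}
The coefficients are smooth, complex and independent of $h$, with $\varrho\neq0$ and $\mathsf g$ a symmetric matrix. The operator is defined by the form
\[
\int\Big(h^2\,\mathsf g\nabla u\cdot\big(\nabla\overline v-\overline v\,\varrho^{-1}\nabla\varrho\big)+Uu\overline v\Big)
\]
on $H^1_0$ or $H^1$. We call $\mathscr P$ \emph{coercive with weight} $W$, where $W\geq0$ is continuous, if
\[
\Re(\mathsf m\,\mathsf g)\geq c\,,\qquad\Re(\mathsf m\,U)\geq cW
\]
for some smooth function $\mathsf m$ and some $c>0$. On $\R^2_+$ we shall always have $\mathsf m=e^{-i\beta}$, $W=t+y^2$ and $U=\OO(W)$, with $\varrho$ and $\mathsf g$ constant outside a compact set. There we add the condition $\sqrt Wu\in L^2$ to the form domain.

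Let $\mathscr P$ be coercive, $u\in\mathrm{Dom}(\mathscr P)$, and $v=e^{\phi/h}u$ with $\phi$ real, bounded and Lipschitz. Testing $(\mathscr P-\lambda)u$ against $\overline{\mathsf m}e^{2\phi/h}u$ and using Young's inequality gives the Agmon estimate
\begin{equation}\label{eq.agmon}
\|h\nabla v\|^2+\int W|v|^2\leq C\int\big(|\nabla\phi|^2+|\lambda|+h^2\big)|v|^2+C\|e^{\phi/h}(\mathscr P-\lambda)u\|\,\|v\|\,.
\end{equation}

\subsection{An isospectral operator}

\begin{proposition}\label{prop.iso}
There is an operator $\mathscr M_h$ of the form \eqref{eq.class} on $\Omega$ with the same eigenvalues and algebraic multiplicities as $\mathscr L_{h,\alpha}$. It is coercive, with a weight that vanishes only at the $A_j$. Near each $A_j$, in coordinates centered at $A_j$ in which $\Omega=\{t>0\}$, it equals
\begin{equation}\label{eq.local}
\omega_1\big(-h^2e^{-\ell}\partial_te^\ell\partial_t+t\big)+\omega_2\big(-h^2e^{-\ell}\partial_ye^\ell(1+\gamma)\partial_y+y^2+w\big)\,,
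\end{equation}
where $\gamma,\ell,w$ are analytic, $\gamma,\ell=\OO(t)$ and $w=\OO(t^2+|ty|+|y|^3)$.
\end{proposition}

\begin{proof}
To a deformation $\Phi:\overline\Omega\to\C^2$ we attach the operator \eqref{eq.class} with
\[
\varrho=\det\Phi'\,,\qquad\mathsf g=(\Phi'^{\,T}\Phi')^{-1}\,,\qquad U=e^{i\alpha}V\circ\Phi\,.
\]
Composing $\Phi$ with a diffeomorphism of $\overline\Omega$ gives a similar operator.

Suppose that $\Phi$ depends holomorphically on $\theta$ in a connected neighborhood of $0$, with bounded coefficients and $\Re(e^{-i\beta}\mathsf g)\geq c$. Suppose also that the operators are similar for small real $\theta$. After multiplication by $e^{-i\beta}$, they form a family of type (B) \cite[Chap.~VII]{Kato}, with a common point in their resolvent sets. The traces of the $k$-th powers of the resolvent, $k\geq3$, are holomorphic in $\theta$ and constant for small real $\theta$. Hence they are constant. By Lidskii's theorem, the eigenvalues and their multiplicities do not depend on $\theta$. We use this principle twice.

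\emph{A small global deformation.} At $A_j$, let $\alpha_k\in\{\alpha,\alpha-\pi\}$ be the argument of $e^{i\alpha}V_k$, so that $\alpha_kV_k>0$. By \eqref{eq.taylor}, the field
\[
X=\tfrac{\alpha_1}3\,t\partial_t+\tfrac{\alpha_2}4\,y\partial_y
\]
satisfies $XV\geq c(t+y^2)$ near $A_j$. Near any other point of $\Sigma$ there is a field tangent to $\partial\Omega$ with $XV>0$. A partition of unity gives a smooth real field $X$ that is tangent to $\partial\Omega$, is supported where the data are analytic, has the above form near each $A_j$, and satisfies $XV>0$ on the rest of $\Sigma$. Let $W$ equal $t+y^2$ near each $A_j$ and be positive elsewhere on $\overline\Omega$. Then $C_0V^2+XV\geq cW$ for some $C_0$.

In a collar of $\partial\Omega$, define $\Phi_\theta=\mathrm{Id}+\theta X$ in the coordinates $(t,y)$. Near each $A_j$, add a cutoff times $\exp(\theta X)-\mathrm{Id}-\theta X$. Away from $\partial\Omega$, use $\mathrm{Id}+\theta X$ in Cartesian coordinates, and patch the two maps with a cutoff. The result is holomorphic in small $\theta$, is a diffeomorphism of $\overline\Omega$ for real $\theta$, equals $\exp(\theta X)$ near the $A_j$, and satisfies
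\[
V\circ\Phi_\theta=V+\theta XV+\OO(|\theta|^2W)\,.
\]
Take $\mathsf m=e^{-i\beta}(1-i\delta_0V)$, with $\delta_0>0$ so small that $\Re\mathsf m>0$. For $\theta=-i\epsilon_0$ with $\epsilon_0>0$ small, we have $\Re(\mathsf m\mathsf g)\geq c$ and
\[
\Re(\mathsf mU)=\delta_0V^2+\epsilon_0XV+\OO(\epsilon_0^2W)\geq c\,\epsilon_0W\,.
\]

\emph{A large local deformation.} Let $0\leq\chi\leq1$ equal $1$ near $A_j$. We can make both its support and $\sup(|t|+|y|)|\nabla\chi|$ as small as we wish, by taking a slowly varying function of $\log(t^2+y^2)$. Compose $\Phi_{-i\epsilon_0}$ with
\[
(t,y)\mapsto(e^{\theta\chi\alpha_1/3}t,\,e^{\theta\chi\alpha_2/4}y)\,,
\]
for $\theta$ near the segment $[0,-i(1-\epsilon_0)]$. For $\theta$ on this segment, put $\sigma=\epsilon_0+|\theta|\chi\in[\epsilon_0,1]$. On $\supp\chi$, in the coordinates $(t,y)$,
\begin{align*}
\mathsf g&=\mathrm{diag}(e^{2i\sigma\alpha_1/3},e^{i\sigma\alpha_2/2})+o(1)\,,\qquad\mathsf m=e^{-i\beta}+o(1)\,,\\
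U&=|V_1|e^{i(1-\sigma/3)\alpha_1}t+|V_2|e^{i(1-\sigma/2)\alpha_2}y^2+o(1)W\,,
\end{align*}
where $o(1)$ is arbitrarily small by the choice of $\chi$. The four arguments in $\mathsf g$ and $U$ stay in a compact subset of $(\alpha-\pi,\alpha)=\left(\beta-\frac\pi2,\beta+\frac\pi2\right)$. Thus coercivity persists and the principle applies.

At the end of the segment, $\sigma=1$ near $A_j$. The Euclidean metric is $\dd t^2+(1-t\kappa(y))^2\dd y^2$, where $\kappa$ is the curvature. A real rescaling of $t$ and $y$ now gives \eqref{eq.local}.
\end{proof}

\subsection{Reduction to the half-plane}
For $s\in[0,1]$, let $\mathscr N^j_{h,s}$ be the operator \eqref{eq.local} on $\R^2_+$ with $(\gamma,\ell,w)$ replaced by $s\chi\cdot(\gamma,\ell,w)$. Here $\chi$ is a fixed cutoff equal to $1$ near the origin. We take its support so small that $\mathscr N^j_{h,s}$ is coercive with weight $t+y^2$, uniformly in $s$. The resolvent is compact and depends continuously on $s$. The operator $\mathscr N^j_{h,0}$ is the normal model of Section \ref{sec.heur}.

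The next lemma is the usual decoupling of wells, compare \cite{HS84}.

\begin{lemma}\label{lem.decouple}
There exist $c_1,r_1>0$ such that the following holds for small $h$.
\begin{enumerate}[\rm(i)]
\item If $|\lambda|<r_1$ and $\|(\mathscr N^j_{h,1}-\lambda)^{-1}\|\leq e^{c_1/h}$ for $1\leq j\leq J$, then $\lambda\notin\mathrm{sp}(\mathscr M_h)$.
\item Let $\mathcal D\subset D(0,r_1)$ be a union of at most $J$ closed disks, and suppose that these bounds hold on $\partial\mathcal D$. If $\mathscr N^j_{h,1}$ has $n_j\leq1$ eigenvalues in $\mathcal D$, then $\mathscr M_h$ has $\sum_jn_j$ eigenvalues in $\mathcal D$. All are counted with algebraic multiplicity.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose cutoffs $\chi_j,\tilde\chi_j$, $0\leq j\leq J$, with $\sum\chi_j=1$ and $\tilde\chi_j=1$ near $\supp\chi_j$. We require that $\tilde\chi_0$ vanish near all the $A_j$, and that $\tilde\chi_1,\dots,\tilde\chi_J$ have disjoint supports on which $\mathscr M_h=\mathscr N^j_{h,1}$. We take the cutoffs independent of $t$ near $t=0$, so that they preserve the boundary condition.

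Put $\mathscr N^0_{h,1}=\mathscr M_h+\overline{\mathsf m}\chi_*$, where $\chi_*\geq0$ is positive at the $A_j$ and vanishes on $\supp\tilde\chi_0$. Let $R_j=(\mathscr N^j_{h,1}-\lambda)^{-1}$. By \eqref{eq.agmon} with $\phi=0$, the resolvent $R_0$ is holomorphic and bounded for $|\lambda|<r_1$, if $r_1$ is small.

Apply \eqref{eq.agmon} to $u=R_j\chi_jf$. Take for $\phi$ a small fixed multiple of a cutoff equal to $1$ on $\supp\nabla\tilde\chi_j$ and to $0$ on $\supp\chi_j$. The weight is bounded below on $\supp\phi$, so $\|v\|+\|h\nabla v\|\leq C(\|u\|+\|f\|)$. Hence, for some $c>0$ independent of $c_1$,
\[
(\mathscr M_h-\lambda)\sum_j\tilde\chi_jR_j\chi_j=1+\sum_j[\mathscr M_h,\tilde\chi_j]R_j\chi_j=1+\OO(e^{(c_1-c)/h})\,.
\]
In the same way, after decreasing $c$, an eigenfunction $u$ of $\mathscr N^j_{h,1}$ with eigenvalue in $D(0,r_1)$ satisfies $\|(1-\chi_j)u\|\leq Ce^{-c/h}\|u\|$. We choose $c_1=c/4$. Since $\mathscr M_h-\lambda$ has index zero, (i) follows.

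For (ii), let $\Pi$ and $\Pi'$ be the Riesz projectors of $\mathscr M_h$ and $\bigoplus_{j\geq1}\mathscr N^j_{h,1}$ for $\mathcal D$. Put $\mathsf ru=(\chi_ju)_{j\geq1}$ and $\mathsf e(u_j)=\sum_{j\geq1}\tilde\chi_ju_j$. Integration over $\partial\mathcal D$ and the decay of the eigenfunctions give
\[
\Pi=\mathsf e\,\Pi'\mathsf r+\OO(e^{-2c_1/h})\,,\qquad\mathsf r\,\mathsf e\,\Pi'=\Pi'+\OO(e^{-3c_1/h})\,,\qquad\Pi'=\OO(e^{c_1/h})\,.
\]
Thus $\Pi'\mathsf r$ is injective on $\mathrm{Ran}\,\Pi$, and $\mathsf r\,\Pi\,\mathsf e=1+o(1)$ on $\mathrm{Ran}\,\Pi'$. The two ranks are equal.
\end{proof}

\subsection{Rescaling}\label{sec.scale}
We now fix $j$ and drop it from the notation. Let $\mu>0$ be small and independent of $h$, and set
\[
\epsilon=\mu^{\frac12}\,,\qquad\hbar=h/\mu^3\,,\qquad\nu=\mu\,\omega_2/\omega_1\,.
\]
The substitution $(t,y)\to(\mu^2t,\mu^{3/2}y)$ turns $(\omega_1\mu^2)^{-1}\mathscr N_{h,s}$ into
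\begin{equation}\label{eq.P}
P=-\hbar^2\boldsymbol\Delta+t+\nu(y^2+w)\,,\qquad\boldsymbol\Delta=e^{-\ell}\partial_te^\ell\partial_t+\nu e^{-\ell}\partial_ye^\ell(1+\gamma)\partial_y\,,
\end{equation}
with new functions $\gamma,\ell,w$ proportional to $s$. On any fixed bounded subset of $\C^2$ they are holomorphic for small $\mu$, and
\begin{equation}\label{eq.small}
\gamma,\ell=\OO(\mu^2),\quad w=\OO(\epsilon),\quad\gamma(0,y)=0,\quad w(0,y)=\OO(\epsilon|y|^3),\quad\partial_tw(0,0)=0\,.
\end{equation}
By \eqref{eq.nonreal},
\begin{equation}\label{eq.key}
|a+\nu b|\geq c\,(|a|+\mu|b|)\qquad\text{for all }a,b\in\R\,.
\end{equation}
We write $H_1=\hbar^2D_t^2+t$ on $\R_+$ and $H_2=\hbar^2D_y^2+y^2$ on $\R$. Their eigenvalues are $a_m=\hbar^{2/3}z_m$ and $b_n=(2n-1)\hbar$, for $m,n\geq1$. We also use the notation $b_n$ for $n\leq0$.

From now on, constants are independent of $s$ and $\hbar$. They are also independent of $\mu$, unless $\mu$ appears as a subscript. The parameter $\hbar$ is always taken small last.

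\section{Localization estimates}\label{sec.loc}

We replace an approximate eigenfunction by a holomorphic one whose size is known precisely for complex $y$.

\begin{proposition}\label{prop.hol}
There exist $\delta\in(0,1)$ and $C>0$ such that, for every $\varkappa>0$, one can find $K,\mu_0>0$ with the following property. Suppose that $\mu<\mu_0$, that $\hbar$ is small, and that
\begin{equation}\label{eq.quasi}
|z|\leq\mu\epsilon\,,\qquad u\in\mathrm{Dom}(P)\,,\qquad\|u\|=1\,,\qquad\|(P-z)u\|\leq e^{-K/\hbar}\,.
\end{equation}
Then there is a holomorphic function $\tilde u$ on $D(0,3)\times\C$ that satisfies the boundary condition at $t=0$ and, for $|t|<3$, $|y|\leq8$ and $t_0\in[0,2]$,
\begin{align}
|e^{y^2/2\hbar}\tilde u(t,y)|&\leq\exp\big((\varkappa-\delta t_0^{3/2}+C|t-t_0|)/\hbar\big)\,,\label{eq.hol1}\\
|e^{y^2/2\hbar}(P-z)\tilde u(t,y)|&\leq e^{-1/\hbar}\,.\label{eq.hol2}
\end{align}
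Moreover, $|e^{y^2/2\hbar}\tilde u|\geq1$ at some point of $\left[0,\frac14\right]\times\{|y|=1\}$.
\end{proposition}

Let $f_0,f_1,\dots$ be the real normalized eigenfunctions of $H_2$, and let $n_0=\lfloor1/\hbar\rfloor$. For $M\geq1$, define the weight $T$ by
\[
Tf_n=e^{M\min(n,n_0)/2}f_n\,.
\]
Analytic multipliers are almost diagonal in this basis.

\begin{lemma}\label{lem.band}
Let $R\geq8e^M$. Suppose that $g$ is bounded by $1$ on $\R\cup D(0,R)$ and holomorphic in $D(0,R)$. Then $\|TgT^{-1}\|+\|T^2gT^{-2}\|\leq C$, with $C$ an absolute constant.
\end{lemma}

\begin{proof}
By Cauchy's inequalities, $g$ differs on $\R$ from its Taylor polynomial of degree $k-1$ by at most $3(2|y|/R)^k$. Multiplication by $y$ shifts the Hermite index by one, and $\|y^kf_n\|\leq(2\hbar(n+k))^{k/2}$. So, for $n,k\leq n_0$, the component of $gf_n$ on the indices $\geq n+k$ has norm at most $3(4/R)^k$.

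The matrix of $g$ is symmetric. The entries of $T^2gT^{-2}-g$ vanish when both indices $n,n'$ are at least $n_0$. The other entries with $|n-n'|\leq n_0$ are bounded by $3\cdot2^{-|n-n'|}$, and Schur's test applies to them. The remaining part has Hilbert--Schmidt norm at most $3\sqrt{2n_0}\,2^{-n_0}$. The same bounds hold for $TgT^{-1}-g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.hol}]
We choose $M$ large, then $R\geq8e^M$ large, then $K$ large, and finally $\mu_0$ small. Constants $C_M$ may depend on $M$ and $R$, while constants $C$ do not.

\emph{Step 1: decay in the real domain.} Apply \eqref{eq.agmon} to $\mathscr N_{h,s}$, in the unscaled variables, with
\[
\phi=2\delta\min(t^{3/2}+y^2,\,2\mu^3R^2)\,.
\]
Since $|\nabla\phi|^2\leq16\delta^2W$, this term is absorbed for a small fixed $\delta$. We have $|\lambda|\leq C\mu^3\epsilon$, and $\phi/h\leq C\epsilon/\hbar$ on the set where $W=\OO(\mu^3\epsilon)$. If $K\geq4\delta R^2$, we obtain, in the rescaled variables,
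\begin{equation}\label{eq.realdecay}
\big\|e^{2\delta\min(t^{3/2}+y^2,\,2R^2)/\hbar}(|u|+|\nabla u|)\big\|\leq e^{C\epsilon/\hbar}\,.
\end{equation}
Fix $\chi\in\mathscr C_0^\infty(-1,1)$ equal to $1$ on $\left[-\frac12,\frac12\right]$, and put $u^\cut=\chi(t/R)\chi(y/R)u$. For $R$ and $K$ large,
\[
\|(P-z)u^\cut\|\leq e^{-2M/\hbar}\,.
\]
In the rest of this proof we multiply $\gamma,\ell,w$ by $\chi(y/2R)$ for real $y$. This does not change $P$ for $|y|<R$.

\emph{Step 2: decay of the Hermite coefficients.} Write $P=H_1+\nu H_2+P'$, where
\[
P'=\nu(\hbar D_y\gamma\,\hbar D_y+w)-\hbar^2\big(\ell_t\partial_t+\nu(1+\gamma)\ell_y\partial_y\big)\,.
\]
Let $\Psi=T^2u^\cut$ and test $(P-z)u^\cut$ against $T^2\Psi$. The weight commutes with $H_1$ and $H_2$, and $\|T^{\pm2}\hbar D_yT^{\mp2}\Psi\|\leq C_M\|H_2^{1/2}\Psi\|$. We estimate the contribution of $P'$ by Lemma \ref{lem.band} and \eqref{eq.small}, and that of $H_1+\nu H_2$ by \eqref{eq.key}. For small $\mu$ this gives
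\[
\|H_1^{1/2}\Psi\|^2+\mu\|H_2^{1/2}\Psi\|^2\leq C_M\mu\epsilon\|\Psi\|^2+Ce^{-M/\hbar}\|\Psi\|\,.
\]
If $\|\Psi\|\geq1$, at least half of $\|\Psi\|^2$ is therefore carried by the indices with $\hbar n\leq C_M\epsilon$. On these indices $T^2\leq e^{C_M\epsilon/\hbar}$. In all cases,
\begin{equation}\label{eq.Psi}
\|\Psi\|+\|\hbar\partial_t\Psi\|+\|H_2^{1/2}\Psi\|\leq e^{C_M\epsilon/\hbar}\,.
\end{equation}

\emph{Step 3: extension in $t$.} Let $\Pi$ be the orthogonal projector onto $\mathrm{span}(f_0,\dots,f_{n_0})$. For functions of $t$ with values in $\mathrm{Ran}\,\Pi$, the equation $\Pi(P-z)\tilde u=0$ is a linear differential system, holomorphic for $|t|\leq3$. Let $\tilde u$ be its solution with the same Cauchy data at $t=0$ as $\Pi u^\cut$. It is entire in $y$ and satisfies the boundary condition.

Written for $(\tilde u,\hbar\partial_t\tilde u)$, the system has a matrix of norm at most $C/\hbar$. By Lemma \ref{lem.band}, the same is true for the norm $\|T\cdot\|$ once $\mu$ is small.

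Since $(1-\Pi)u^\cut=e^{-Mn_0}(1-\Pi)\Psi$, estimate \eqref{eq.Psi} shows that $\Pi u^\cut$ solves the system on $(0,3)$ up to $\OO(e^{(1-M)/\hbar})$ in $L^2$. By Gronwall's lemma, $\tilde u-\Pi u^\cut$ and its derivative are at most $e^{(C-M)/\hbar}$ on $[0,3]$. In the norm $\|T\cdot\|$ they are at most $e^{(C-M/2)/\hbar}$.

On the strip $t_0<t<t_0+\hbar$, use $\|Tu^\cut\|^2\leq\|\Psi\|\|u^\cut\|$ with \eqref{eq.realdecay} and \eqref{eq.Psi}, and do the same for $\hbar\partial_tu^\cut$. This bounds the weighted Cauchy data of $\tilde u$ at some point of $[t_0,t_0+\hbar]$. Gronwall's lemma along complex segments from that point gives, for large $M$,
\begin{equation}\label{eq.Tu}
\|T\tilde u(t)\|+\|T\hbar\partial_t\tilde u(t)\|\leq\exp\big((C_M\epsilon-\delta t_0^{3/2}+C|t-t_0|)/\hbar\big)\,,\qquad|t|\leq3\,.
\end{equation}

\emph{Step 4: extension in $y$.} We have $e^{y^2/2\hbar}f_n(y)=(\pi\hbar)^{-1/4}p_n(\sqrt{2/\hbar}\,y)$, where the polynomials $p_n$ satisfy $p_n'=\sqrt n\,p_{n-1}$ and $|p_n(0)|\leq1$. Taylor's formula gives $|p_n(\xi)|\leq e^{\sqrt n|\xi|}$. Since $\sqrt{2n/\hbar}\,|y|-Mn/2\leq|y|^2/(M\hbar)$,
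\begin{equation}\label{eq.pointwise}
|e^{y^2/2\hbar}g(y)|\leq\hbar^{-1}e^{|y|^2/(M\hbar)}\|Tg\|\,,\qquad g\in\mathrm{Ran}\,\Pi,\quad y\in\C\,.
\end{equation}
With \eqref{eq.Tu}, this proves \eqref{eq.hol1} if $64/M+C_M\epsilon<\varkappa$.

For real $y$ we have $(P-z)\tilde u=(1-\Pi)P'\tilde u$. By Lemma \ref{lem.band}, its norm in $L^2(\R)$ is at most $e^{-Mn_0/2}\|TP'\tilde u\|\leq e^{(C-M/2)/\hbar}$. For complex $|y|\leq9$, the function $(P-z)\tilde u$ is bounded by $e^{C/\hbar}$, by \eqref{eq.Tu}, \eqref{eq.pointwise} and the system. Interpolating between its $L^2$ norm and its derivative bounds it by $e^{(C-M/4)/\hbar}$ on $[-1,1]$. The two-constants theorem then bounds it by $e^{(C-cM)/\hbar}$ for $|y|\leq8$. This is \eqref{eq.hol2} when $M$ is large.

Finally, \eqref{eq.realdecay} shows that the norm of $u$ on $\left[0,\frac14\right]\times\left[-\frac12,\frac12\right]$ tends to $1$. So does that of $\tilde u$. Hence $|\tilde u|\geq1$ somewhere on this rectangle, and the maximum principle in $y$ gives the last assertion.
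\end{proof}

\section{Invariant tori}\label{sec.tori}

We write $y=e^{i\varphi}$, $\T=\R/2\pi\Z$ and $\T_\rho=\{\varphi\in\C/2\pi\Z:|\Im\varphi|<\rho\}$. By \eqref{eq.nonreal}, we can fix a small $\vartheta>0$ such that
\begin{equation}\label{eq.sector}
|\Im(\nu\sqrt d)|\geq c\,|\nu\sqrt d|\qquad\text{when }|\arg d|<3\vartheta\,.
\end{equation}
Let
\[
\mathcal S=\{(a,b)\in\C^2:0<|a|<L\mu\epsilon,\ |\arg a|<\vartheta,\ |b|<L\epsilon\}\,.
\]
By \eqref{eq.key}, we can fix $L$, the same for all the $A_j$, so that $\mathcal S$ contains every real pair with $a>0$ and $|a+\nu b|\leq10\mu\epsilon$.

\begin{proposition}\label{prop.torus}
For small $\mu$ and all $(a,b)\in\mathcal S$, there exist
\begin{itemize}
\item a number $F(a,b)$,
\item holomorphic coordinates $(x,\psi)=(t,\varphi)+\OO(\mu\epsilon)$, ranging over $D(0,5)\times\T_3$, with $x=\partial_t\psi=0$ on $\{t=0\}$,
\item a multivalued function $\Theta$ of $Y=e^{i\psi}$, with single-valued derivative $\Theta'=iY+\OO(\epsilon)$ and period $\oint\Theta'\dd Y=\pi b$,
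\end{itemize}
such that
\begin{equation}\label{eq.separated}
P-F(a,b)=\mathsf E\,(\hbar^2D_x^2+x-a)+\nu\,\mathsf G\,\big(\hbar^2D_Y^2-\Theta'(Y)^2\big)-\hbar^2(e_1\partial_x+e_2\partial_Y)\,.
\end{equation}
Here $\mathsf E,\mathsf G=1+\OO(\epsilon)$ and $e_1,e_2=\OO(\mu\epsilon)$ are holomorphic functions. All these objects are independent of $\hbar$, holomorphic in $(a,b)$ and continuous in $s$, and the estimates are uniform on $\mathcal S$. Moreover,
\begin{equation}\label{eq.dF}
\partial_aF=1+\OO(\epsilon)\,,\qquad\partial_bF=\nu(1+\OO(\epsilon))\,,\qquad F=a+\nu b+\OO_\mu(|a|^2+|b|^2)\,,
\end{equation}
and $F=a+\nu b$ when $s=0$.
\end{proposition}

The absence of small divisors enters through the following fact.

\begin{lemma}\label{lem.ode}
Let $\Re\lambda\neq0$ and $f\in\mathscr C([-1,1])$. The problem $g'-\lambda g=f$, $g(-1)=g(1)$, has a unique solution. It is holomorphic in $\lambda$, and $\max|g|\leq\max|f|/|\Re\lambda|$.
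\end{lemma}

\begin{proof}
Extend $f$ periodically. If $\pm\Re\lambda>0$, the solution is $g(\sigma)=-\int_0^{\pm\infty}e^{-\lambda\tau}f(\sigma+\tau)\,\dd\tau$.
\end{proof}

The rest of this section proves Proposition \ref{prop.torus}. We first use two auxiliary parameters $z$ and $d\neq0$, with $|z|,|d|<L'\mu\epsilon$ and $|\arg d|<3\vartheta$. Here $L'$ is fixed and much larger than $L$. Holomorphic remainders are differentiated by Cauchy's inequalities, on slightly smaller domains. The principal symbol of $P$ is
\[
p=\tau^2+t+\nu q(t,y,\eta)\,,\qquad q=(1+\gamma)\eta^2+y^2+w\,.
\]

\subsection{The motion between two reflections}\label{sec.between}
We parametrize part of $p^{-1}(z)$ by $(\sigma,\varphi,v)$, where $|\sigma|<2$, $\varphi\in\T_7$ and $|v|^2<4L'\mu\epsilon$. Put $\tau=\sigma v$, and define $\eta=iy+\OO(\epsilon)$ by
\[
\nu q(0,y,\eta)=z-v^2\,.
\]
Let $\eta_0$ be the value of $\eta$ at $v=0$. Then $\eta^2-\eta_0^2=-v^2/\nu$, so
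\[
(\eta-\eta_0)\,\dd y=-\frac{v^2}{2\nu}(1+\OO(\epsilon))\,\dd\varphi\,.
\]
The equation $p=z$ becomes $t+\nu\big(q(t,y,\eta)-q(0,y,\eta)\big)=(1-\sigma^2)v^2$. Its small solution is
\[
t=(1-\sigma^2)v^2(1+\OO(\mu\epsilon))\,.
\]
The boundary now corresponds to $\sigma=\pm1$, and the reflection law identifies $(1,\varphi,v)$ with $(-1,\varphi,v)$.

Let $\Xi=\int_0^v\sigma t\,\dd v=\frac13\sigma(1-\sigma^2)v^3(1+\OO(\mu\epsilon))$. Then
\begin{equation}\label{eq.oneform}
\eta\,\dd y-t\,\dd\tau=\eta_0\,\dd y-\dd\Xi-\frac1{2\nu}Q_1\,\dd\varphi-\frac23Q_2\,\dd\sigma\,,
\end{equation}
where
\begin{align*}
Q_1&=-2\nu\big(iy(\eta-\eta_0)+\partial_\varphi\Xi\big)=v^2(1+\OO(\epsilon))\,,\\
Q_2&=\tfrac32(tv-\partial_\sigma\Xi)=v^3(1+\OO(\epsilon))\,.
\end{align*}
We look for a graph $v=v(\sigma,\varphi)$, with $\sigma\in[-1,1]$ and $v(1,\cdot)=v(-1,\cdot)$, on which \eqref{eq.oneform} is closed. Closedness means that $\partial_\sigma Q_1=\frac{4\nu}3\partial_\varphi Q_2$ along the graph.

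We take as unknown the function $f$ given by $Q_1=d(1+f)$. For $|f|<\frac12$, this relation can be solved for $v=\sqrt{d(1+f)}\,(1+\OO(\epsilon))$. At $\sigma=\pm1$ we have $\Xi=0$, so the relation between $v$ and $f$ is the same at both ends. Furthermore,
\[
\tfrac23Q_2=d^{3/2}\big(\tfrac23+f+\mathcal Q(\sigma,\varphi,f)\big)\,,\qquad\mathcal Q=\tfrac23(1+f)^{3/2}-\tfrac23-f+\OO(\epsilon)\,.
\]
The problem becomes
\begin{equation}\label{eq.burgers}
\partial_\sigma f=2\nu\sqrt d\;\partial_\varphi\big(f+\mathcal Q(\sigma,\varphi,f)\big)\,,\qquad f(1,\cdot)=f(-1,\cdot)\,.
\end{equation}
As in \cite{MS03}, this is a nonlinear Cauchy--Riemann equation. It degenerates as $d\to0$, but the nonlinear term carries the same factor $\sqrt d$ as the linear one.

We work in the Banach algebra of functions $f=\sum_{j\in\Z}f_j(\sigma)e^{ij\varphi}$, with continuous coefficients and norm $\sum_je^{6|j|}\max_{[-1,1]}|f_j|$. Define $\mathcal Kg$ as follows. Its zeroth coefficient is $0$. For $j\neq0$, its $j$-th coefficient is the periodic solution of
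\[
u'-\lambda_ju=\lambda_jg_j\,,\qquad\lambda_j=2ij\nu\sqrt d\,.
\]
By Lemma \ref{lem.ode} and \eqref{eq.sector}, $\|\mathcal K\|\leq C$ uniformly in $d$.

On a ball of small radius $\rho$, the map $f\mapsto\mathcal Q(\cdot,\cdot,f)$ is bounded by $C(\epsilon+\rho^2)$ and has Lipschitz constant $C(\epsilon+\rho)$. So $f=\mathcal K\mathcal Q(\cdot,\cdot,f)$ has a unique solution in a small fixed ball. It solves \eqref{eq.burgers} and has mean zero in $\varphi$. It is holomorphic in $(d,z)$ and continuous in $s$. Its norm is $\OO(\epsilon)$, and \eqref{eq.burgers} gives $\partial_\sigma f=\OO(\epsilon)$ on $\T_{11/2}$.

\subsection{The phase functions}
Along the complex bicharacteristics of $p$ we have $\dot\tau=-1+\OO(\mu\epsilon)$. We may thus use $\tau$ as time, and $\dd y/\dd\tau$ and $\dd\eta/\dd\tau$ are $\OO(\mu)$. Let $\Lambda\subset p^{-1}(z)$ be the flow-out of the curve $\{\sigma=0\}$ of our graph. It is a holomorphic Lagrangian manifold, and it is a graph over $(\tau,\varphi)\in D(0,20)\times\T_5$. Hence it is given by $t=-\partial_\tau S$, $\eta=\partial_yS$, for a multivalued function $S$ with
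\[
\partial_yS=iy+\OO(\epsilon)\,,\qquad\partial_\tau S=\tau^2+\OO(\mu\epsilon)\,.
\]
The second estimate follows from the first one and $p=z$.

We claim that $\Lambda$ contains the graph of Section \ref{sec.between} over $[-1,1]\times\T_4$. On that graph, $\partial_\sigma\tau=\sqrt d(1+\OO(\epsilon))$ and $\partial_\varphi\tau=\OO(\sqrt{|d|})$. The images of $\partial_\sigma$ and $\partial_\varphi$ are therefore independent over $\C$. Since \eqref{eq.oneform} is closed, they span a Lagrangian plane in $\ker\dd p$, and such a plane contains the Hamilton field $H_p$. Comparing the components along $\tau$ and $\varphi$ shows that $H_p$ is proportional to $\partial_\sigma+\OO(\mu)\partial_\varphi$. The integral curves of this field join each point to $\{\sigma=0\}$ within one complex bicharacteristic. This proves the claim.

We now pass to phases of Airy type, as in \cite{CFU57,Lu66}. For $|t|<9$, $\varphi\in\T_4$ and $|\tau|<10$, Weierstrass factorization gives
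\[
t+\partial_\tau S=e(\tau)\big((\tau-\tau_c)^2-\Gamma\big)\,,
\]
where $e=1+\OO(\mu\epsilon)$, $\tau_c=\OO(\mu\epsilon)$ and $\Gamma=-t+\OO(\mu\epsilon)$ are holomorphic in $(t,\varphi)$. Let $\phi_\pm$ be the values of $t\tau+S$ at its critical points $\tau_c\pm\sqrt\Gamma$. Integrating between these points gives $\phi_\pm=\theta\mp\frac23(-\zeta)^{3/2}$, where
\begin{align*}
\theta&=\tfrac12(\phi_++\phi_-)=S(0,y)+\OO(\mu\epsilon)\,,\\
\zeta&=-\Gamma\Big(\frac34\int_{-1}^1(1-\sigma^2)\,e(\tau_c+\sigma\sqrt\Gamma)\,\dd\sigma\Big)^{\frac23}=t+\OO(\mu\epsilon)\,.
\end{align*}
Both expressions are even in $\sqrt\Gamma$, hence holomorphic. The functions $\zeta$ and $\theta-S(0,y)$ are single-valued.

Let $\langle\cdot,\cdot\rangle$ be the bilinear form associated with $\tau^2+\nu(1+\gamma)\eta^2$. The graphs of $\dd\phi_\pm$ lie in $\Lambda\subset p^{-1}(z)$. The sum and difference of the two eikonal equations give
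\begin{equation}\label{eq.eikonal}
\langle\dd\theta,\dd\theta\rangle-\zeta\langle\dd\zeta,\dd\zeta\rangle+t+\nu(y^2+w)=z\,,\qquad\langle\dd\theta,\dd\zeta\rangle=0\,.
\end{equation}

By the claim, the two points of $\Lambda$ above $(0,y)$ are those with $\sigma=\pm1$. They have $\tau=\pm v(1,\varphi)$ and the same $\eta$. So, on $\{t=0\}$, we have $\Gamma=v(1,\varphi)^2$ and $\partial_y\phi_+=\partial_y\phi_-$. It follows that $\zeta(0,y)$ is a constant, which we call $-a$, and that
\begin{equation}\label{eq.a}
a=d(1+\OO(\epsilon))\,.
\end{equation}
The second equation in \eqref{eq.eikonal} then gives $\partial_t\theta(0,y)=0$.

Put $\Theta=\theta(0,\cdot)$ and define $b$ by $\pi b=\oint\Theta'\dd y$. Here $\Theta'$ is the value of $\eta$ at $\sigma=1$. Since $Q_1$ has mean $d$,
\begin{equation}\label{eq.b}
\nu b=I(z)-d\,,\qquad I(z)=\frac\nu\pi\oint\eta_0\,\dd y\,.
\end{equation}
We have $I'(z)=\frac1{2\pi}\oint\dd y/\eta_0=1+\OO(\epsilon)$. For $z=0$, the function $\eta_0$ equals
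\[
\eta_*=iy\big(1+w(0,y)/y^2\big)^{1/2}\,,
\]
which is holomorphic for $|y|\leq1$ by \eqref{eq.small}. Thus $I(0)=0$.

\subsection{Proof of Proposition \ref{prop.torus}}
By \eqref{eq.a} and Rouch\'e's theorem, $d$ is a holomorphic function of $(a,z)$ for $0<|a|<L'\mu\epsilon/2$ and $|\arg a|<2\vartheta$. Cauchy's inequalities give $\partial_ad=1+\OO(\epsilon)$ and $\partial_zd=\OO(\epsilon)$, for $a$ as in $\mathcal S$ and $|z|\leq L'\mu\epsilon/2$. We rewrite \eqref{eq.b} as
\[
z=a+\nu b+\big(z-I(z)\big)+\big(d(a,z)-a\big)\,.
\]
The right-hand side is a contraction of the disk $|z|\leq L'\mu\epsilon/2$. We let $F(a,b)$ be its fixed point. It is $\OO(|a|+\mu|b|)$ and satisfies the first two estimates in \eqref{eq.dF}.

Set $x=\zeta+a$, and define $\psi=\varphi+\OO(\mu\epsilon)$ by $\Theta(e^{i\psi})=\theta(t,y)$. Then $x=\partial_t\psi=0$ on $\{t=0\}$. By \eqref{eq.eikonal}, $\langle\dd x,\dd Y\rangle=0$. Hence
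\[
\boldsymbol\Delta=\mathsf E\,\partial_x^2+\nu\mathsf G\,\partial_Y^2+e_1\partial_x+e_2\partial_Y\,,
\]
with $\mathsf E=\langle\dd x,\dd x\rangle$, $\nu\mathsf G=\langle\dd Y,\dd Y\rangle$, $e_1=\boldsymbol\Delta x$ and $e_2=\boldsymbol\Delta Y$. Their estimates follow from \eqref{eq.small} and $(x,Y)=(t,y)+\OO(\mu\epsilon)$. The first equation in \eqref{eq.eikonal} reads
\[
t+\nu(y^2+w)-F=\mathsf E(x-a)-\nu\mathsf G\,\Theta'^2\,.
\]
This proves \eqref{eq.separated}.

For the last estimate in \eqref{eq.dF}, evaluate the first equation in \eqref{eq.eikonal} and its $t$-derivative at $t=0$. Since $\theta_t=\zeta_y=0$ there,
\[
\nu q(0,y,\Theta')+a\zeta_t^2=z\,,\qquad\zeta_t^3=1+\nu\,\partial_tq(0,y,\Theta')+\OO(|a|)\,.
\]
Therefore, on $|y|=1$,
\[
\Theta'=\eta_*+\frac{z-a\big(1+\nu\,\partial_tq(0,y,\eta_*)\big)^{2/3}}{2\nu\eta_*}+\OO_\mu(|a|^2+|z|^2)\,.
\]
As $\partial_tq(0,0,0)=0$, the residue theorem gives $\nu b=z-a+\OO_\mu(|a|^2+|z|^2)$, as required.

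Finally, let $s=0$. Then $I(z)=z$. The constant $v=\sqrt d$ makes $Q_2$ constant and $Q_1$ independent of $\sigma$, with mean $d$. It is thus the solution found in Section \ref{sec.between}. On $\Lambda$ we get $t=d-\tau^2$, so $a=d$ and $F=a+\nu b$. \qed

\section{Spectral analysis}\label{sec.spec}

Theorem \ref{thm.main} will follow from the two propositions below. In Section \ref{sec.quasi} we construct holomorphic functions $c_{2k}=\OO_{\mu,k}(1)$ on $\mathcal S$. For $m\geq1$ and $n\in\Z$ with $(a_m,b_n)\in\mathcal S$, put
\[
Z^N_{m,n}=F(a_m,b_n)+\sum_{k=1}^{N-1}\hbar^{2k}c_{2k}(a_m,b_n)\,.
\]
In the Dirichlet case, $N\geq1$ is arbitrary and $\varepsilon_\hbar=\hbar^{2N}$. In the Neumann case, $N=1$ and $\varepsilon_\hbar=\hbar^{4/3}$.

\begin{proposition}[Localization of the spectrum]\label{prop.necessary}
There exist $K,\mu_0>0$, independent of $N$, with the following property. For $\mu<\mu_0$ there is $C_{\mu,N}$ such that, for small $\hbar$ and all $s\in[0,1]$,
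\[
\|(P-z)^{-1}\|\leq e^{K/\hbar}
\]
whenever $|z|\leq\mu\epsilon$ and $|z-Z^N_{m,n}|\geq C_{\mu,N}\,\varepsilon_\hbar$ for all $(m,n)$.
\end{proposition}

\begin{proposition}[Existence of the spectrum]\label{prop.exist}
Let $\mu<\mu_0$ and let $\hbar$ be small. If $|a_m+\nu b_n|\leq\mu\epsilon/2$, then the disk $D(F(a_m,b_n),\hbar^{5/4})$ contains exactly one eigenvalue of $P$ when $n\geq1$, and none when $n\leq0$. This eigenvalue is algebraically simple.
\end{proposition}

We record two facts. By \eqref{eq.dF} and \eqref{eq.key}, real points of $\mathcal S$ satisfy
\begin{equation}\label{eq.bilip}
F(a',b')-F(a,b)=\big(a'-a+\nu(b'-b)\big)(1+\OO(\epsilon))\,,
\end{equation}
and likewise $F(a,b)=(a+\nu b)(1+\OO(\epsilon))$. Next, $z_{m+1}-z_m\sim\pi z_m^{-1/2}$, so $a_{m+1}-a_m\geq c\hbar$ when $a_m\leq1$. Hence
\begin{equation}\label{eq.gap}
|a_{m'}-a_m+\nu(b_{n'}-b_n)|\geq c\mu\hbar\qquad\text{if }(m',n')\neq(m,n)\text{ and }a_m\leq1\,.
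\end{equation}

\subsection{The operator on the cylinder}
Let $(a,b)\in\mathcal S$. Conjugating \eqref{eq.separated} gives
\begin{equation}\label{eq.Ppm}
\begin{split}
P^\pm&:=e^{\mp i\Theta/\hbar}Y^{\frac12}(P-F)Y^{-\frac12}e^{\pm i\Theta/\hbar}\\
&\phantom{:}=\mathsf E(\hbar^2D_x^2+x-a)\pm\hbar(2\nu\mathsf KD_\psi+e_0)-\hbar^2e_1\partial_x+\hbar^2\mathcal R\,,
\end{split}
\end{equation}
where
\[
\mathsf K=\mathsf G\,\frac{\Theta'}{iY}=1+\OO(\epsilon)\,,\qquad e_0=i\nu\mathsf G\Big(\frac{\Theta'}Y-\Theta''\Big)-ie_2\Theta'=\OO(\mu\epsilon)\,.
\]
The operator $\mathcal R$ is of second order in $\psi$ alone. Its coefficients are $\OO(\mu)$ and depend neither on $\hbar$ nor on the sign.

We restrict $P^\pm$ to the cylinder $\mathcal Z=\{(x,\psi)\in[0,1]\times\T\}$. The operator $P$ is formally its own transpose with respect to $e^\ell\dd t\wedge\dd y=\mathsf J\,\dd x\wedge\dd Y$, where $\mathsf J=1+\OO(\epsilon)$. So, if $v$ vanishes near $x=1$,
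\begin{equation}\label{eq.green}
\int_{\mathcal Z}(v'P^+v-vP^-v')\,\mathsf J\,\dd x\,\dd\psi=\hbar^2\int_{x=0}(v'\partial_xv-v\partial_xv')\,\mathsf J\mathsf E\,\dd\psi\,.
\end{equation}

\subsection{Quasimodes}\label{sec.quasi}
We use the Airy ansatz of \cite{Lu66}. For real invariant curves of a billiard, quasimodes of this type are classical \cite{La93}.

\subsubsection{The transport equation}
Regard functions of $(x,\psi)$ as functions of $(\xi,\psi)$ through $x=a-\xi^2$, and put
\[
\mathcal V=-\mathsf ED_\xi+2\nu\mathsf KD_\psi\,.
\]
Let $\mathsf d(\xi)$ be the distance from $\xi$ to the segment $[-\sqrt a,\sqrt a]$. For $\rho\in\left[\frac32,2\right]$ and holomorphic $f=\sum f_j(\xi)e^{ij\psi}$, set
\[
\|f\|_\rho=\sum_{j\in\Z}\,\sup_{|\xi|<\rho}|f_j(\xi)|\,e^{|j|(\rho-3|\nu|\mathsf d(\xi))}\,.
\]
This is an algebra norm. It dominates the supremum on the domain
\[
\{|\xi|<\rho,\ |\Im\psi|+3|\nu|\mathsf d(\xi)<\rho\}\,,
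\]
and that supremum controls $\|f\|_{\rho'}$ for $\rho'<\rho$. So differentiation, and division of an odd function of $\xi$ by $\xi$, are bounded from $\|\cdot\|_\rho$ to $\|\cdot\|_{\rho'}$, uniformly in $a$.

\begin{lemma}\label{lem.transport}
Let $\mu$ be small, independently of $\rho$. If $\|f\|_\rho<\infty$, there are a function $G$ and a constant $c$ with
\[
\mathcal VG=f+c\,,\qquad G(\sqrt a,\cdot)=G(-\sqrt a,\cdot)\,,\qquad\mu\|G\|_\rho+|c|\leq C\|f\|_\rho\,.
\]
They are holomorphic in $(a,b)$ if $f$ is, with locally bounded norm.
\end{lemma}

\begin{proof}
Suppose first that $\mathsf E=\mathsf K=1$. For $j=0$, take $-c$ to be the mean of $f_0$ on the segment, and integrate from $0$. For $j\neq0$, the equation is $G_j'=2ij\nu G_j-if_j$. Lemma \ref{lem.ode}, with $\xi=\sqrt a\,\sigma$, and \eqref{eq.sector} give $\max|G_j|\leq C\max|f_j|/(\mu|j|)$ on the segment.

To reach any other $\xi$, integrate along the straight line from the nearest point of the segment. On this line $\mathsf d$ is the arc length. Homogeneous solutions grow at most like $e^{2|j\nu|\mathsf d}$, while the norm allows $e^{3|j\nu|\mathsf d}$. The gain $C/(\mu|j|)$ therefore persists, and
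\[
\|D_\xi G\|_\rho+\mu\|D_\psi G\|_\rho+\mu\|G\|_\rho+|c|\leq C\|f\|_\rho\,.
\]
Since $\|\mathsf E-1\|_\rho+\|\mathsf K-1\|_\rho=\OO(\epsilon)$, the general case follows by a Neumann series. Each term is given by integrals that are holomorphic in $(a,b)$, and the convergence is uniform.
\end{proof}

\subsubsection{Construction of the quasimodes}
Suppose that $a=a_m$. Let $\mathcal A(x)$ be the real normalized eigenfunction of $H_1$ with eigenvalue $a$. Then $\|\hbar D_x\mathcal A\|^2\leq a$, and $\mathcal A$ and $\mathcal A'$ are $\OO(\hbar^\infty)$ for $x\geq\frac12$.

Split a function $G(\xi,\psi)$ into its even and odd parts, $G=g^0(x,\psi)+\xi g^1(x,\psi)$, and put
\[
[G]=g^0\mathcal A+g^1\hbar D_x\mathcal A\,.
\]
The condition $G(\sqrt a,\cdot)=G(-\sqrt a,\cdot)$ means that $g^1=0$ at $x=0$.

Let $\mathsf DG=D_xg^0+\xi D_xg^1$. Airy's equation gives $\hbar D_x[G]=[\xi G+\hbar\mathsf DG]$, and a direct computation gives $\xi\mathsf D+\mathsf D\xi=-D_\xi$. Hence
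\[
P^+[G]=\big[\hbar(\mathcal V+e_0-ie_1\xi)G+\hbar^2\mathcal R'G\big]\,,\qquad\mathcal R'=\mathsf E\mathsf D^2-ie_1\mathsf D+\mathcal R\,.
\]
By Lemma \ref{lem.transport}, solve $\mathcal Vg=c_1-e_0+ie_1\xi$ with $g=\OO(\epsilon)$, and put $G_0=e^g$. Then, for $k=1,2,\dots$, solve
\[
\mathcal V(G_k/G_0)=c_{k+1}+G_0^{-1}\Big(\sum_{l=2}^kc_lG_{k+1-l}-\mathcal R'G_{k-1}\Big)\,,
\]
using a strictly decreasing sequence of $\rho>\frac32$. These equations do not involve $\hbar$ or the choice of boundary condition. They define bounded holomorphic functions $c_k$ on all of $\mathcal S$. Set
\[
v^\pm=\sum_{k=0}^{2N}(\pm\hbar)^k\big(g_k^0\mathcal A\pm g_k^1\hbar D_x\mathcal A\big)\,.
\]
The operator $P^-$ is obtained from $P^+$ by changing $\hbar$ into $-\hbar$, and Airy's equation is even in $\hbar$. Thus, in $L^2(\mathcal Z)$,
\begin{equation}\label{eq.vpm}
\Big(P^\pm-\sum_{k=1}^{2N-1}(\pm\hbar)^kc_k\Big)v^\pm=\OO_{\mu,N}(\hbar^{2N})\,,\qquad v^\pm=\mathcal A+\OO(\epsilon)\,.
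\end{equation}
In the Dirichlet case, $v^\pm=0$ at $x=0$. In the Neumann case, integrating the identity $(\hbar^2\mathcal A'^2-(x-a)\mathcal A^2)'=-\mathcal A^2$ gives $\mathcal A(0)^2=1/a$. Since $\mathcal A'$ and all the $g^1_k$ vanish at $x=0$, we then have
\begin{equation}\label{eq.neumann}
\partial_xv^\pm|_{x=0}=\OO_\mu(a^{-1/2})\,.
\end{equation}

The coefficients $c_k$ with $k$ odd vanish. To see this, fix a real $(a,b)\in\mathcal S$ and use the Dirichlet quasimodes with $\hbar=(a/z_m)^{3/2}$, $m\to\infty$. Formula \eqref{eq.green}, applied to $\chi(x)v^+$ and $v^-$, gives $\sum_{k<2N}(\hbar^k-(-\hbar)^k)c_k=\OO_{\mu,N}(\hbar^{2N})$ for every $N$.

\subsection{Proof of Proposition \ref{prop.necessary}}
We fix a small $\varkappa<\delta/40$ and take $K$ from Proposition \ref{prop.hol}. We then take $\mu$ small, with $\epsilon\leq\varkappa$. Below, $C$ does not depend on $\varkappa$. Since $P$ has compact resolvent, it suffices to show that \eqref{eq.quasi} implies $z-Z^N_{m,n}=\OO_{\mu,N}(\varepsilon_\hbar)$ for some $(m,n)$.

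Among the points $(a_m,b_n)\in\mathcal S$, choose one, denoted by $(a,b)$, for which
\[
z'=z-F(a,b)
\]
has the least modulus. Comparison with $(a_1,b_1)$ gives $|z'|\leq2\mu\epsilon$, and so $|a+\nu b|\leq4\mu\epsilon$.

\subsubsection{Transfer to the cylinder}
Use the coordinates attached to $(a,b)$, and normalize $\Theta(1)=i/2$. With $\tilde u$ from Proposition \ref{prop.hol}, put
\[
\tilde v=e^{-i\Theta/\hbar}Y^{1/2}\tilde u\,.
\]
This function is single-valued because $b/\hbar$ is an odd integer. It satisfies the boundary condition at $x=0$. In the Neumann case this uses $\partial_t\psi=0$ on the boundary.

We have $-i\Theta=y^2/2+\OO(\epsilon)$ for $|\Re\psi|\leq\pi$. So, on $D(0,2)\times\T_2$ and for all $x_0\in[0,2]$,
\begin{equation}\label{eq.vbound}
|\tilde v|\leq\exp\big((2\varkappa-\delta x_0^{3/2}+C|x-x_0|)/\hbar\big)\,,\qquad|(P^+-z')\tilde v|\leq e^{-1/(2\hbar)}\,.
\end{equation}

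We also need a lower bound. We know that $|\tilde v|\geq e^{-\varkappa/\hbar}$ at a point within distance $\OO(\mu\epsilon)$ of $\left[0,\frac14\right]\times\T$. Let $B$ be the maximum of $|\tilde v|$ on $\left[0,\frac12\right]\times\T$. The two-constants theorem, applied in $x$ and then in $\psi$, gives $e^{-\varkappa/\hbar}\leq B^{1-\iota}e^{C\iota/\hbar}$, where $\iota$ is independent of $\hbar$ and tends to $0$ with $\mu$. Thus $B\geq e^{-2\varkappa/\hbar}$ for small $\mu$. Cauchy's inequalities on disks of radius $\hbar$ give $|\nabla\tilde v|\leq e^{3\varkappa/\hbar}$ on $\mathcal Z$. Therefore
\[
\|\tilde v\|_{L^2([0,1/2]\times\T)}\geq e^{-8\varkappa/\hbar}\,.
\]

Let $v$ be $\chi(x)\tilde v$, normalized in $L^2(\mathcal Z)$ and extended by zero to $\R_+\times\T$. By \eqref{eq.vbound}, $\|[P^+,\chi]\tilde v\|\leq e^{(3\varkappa-\delta/3)/\hbar}$. Also, the $j$-th Fourier coefficient of $\tilde v$ is at most $e^{2\varkappa/\hbar-|j|}$ for $x\in[0,1]$. So the frequencies with $\hbar|j|\geq11\varkappa$ are negligible after normalization. We conclude that
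\begin{equation}\label{eq.v}
\|(P^+-z')v\|=\OO(\hbar^\infty)\,,\qquad\|(\hbar D_\psi)^2v\|\leq11\varkappa\|\hbar D_\psi v\|+\OO(\hbar^\infty)\,.
\end{equation}

\subsubsection{Comparison with a normal operator}
The operator
\[
P_0=H_1-a+2\nu\hbar D_\psi
\]
is normal on $L^2(\R_+\times\T)$. Its eigenvalues are $a_{m'}-a+\nu(b_{n'}-b)$, for $m'\geq1$ and $n'\in\Z$, and its kernel is $\C\mathcal A$. By \eqref{eq.key},
\begin{equation}\label{eq.P0}
\|(H_1-a)v\|+\mu\|\hbar D_\psi v\|\leq C\|P_0v\|\,.
\end{equation}
Moreover, $\|\hbar D_xv\|^2\leq a+\|(H_1-a)v\|$. We estimate each term of $P^+-P_0$ in \eqref{eq.Ppm}, using \eqref{eq.v} for $\hbar^2\mathcal R$. This gives $\|(P^+-P_0)v\|\leq C\varkappa(\|P_0v\|+\mu\hbar)$. For small $\varkappa$, it follows that
\[
\|(P_0-z')v\|\leq C\varkappa(|z'|+\mu\hbar)\,.
\]
By normality, some eigenvalue $a_{m'}-a+\nu(b_{n'}-b)$ lies within this distance of $z'$. Then $|a_{m'}+\nu b_{n'}|\leq7\mu\epsilon$, so $(a_{m'},b_{n'})\in\mathcal S$. The minimality of $|z'|$ and \eqref{eq.bilip} give
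\[
|z'|\leq|z-F(a_{m'},b_{n'})|\leq C\varkappa(|z'|+\mu\hbar)\,.
\]
Hence $|z'|+\|P_0v\|\leq C\varkappa\mu\hbar$. By \eqref{eq.gap}, $v$ is within $C\varkappa$ of $\C\mathcal A$. With \eqref{eq.vpm}, we obtain
\[
\Big|\int_{\mathcal Z}v\,v^-\,\mathsf J\,\dd x\,\dd\psi\Big|\geq c>0\,.
\]

\subsubsection{The quantization condition}
Apply \eqref{eq.green} to $v$ and $v^-$. By \eqref{eq.vpm}, \eqref{eq.v} and the vanishing of the odd coefficients,
\[
|z-Z^N_{m,n}|\leq C_{\mu,N}\hbar^{2N}+C\hbar^2\int_{x=0}|v\,\partial_xv^-|\,\dd\psi\,.
\]
In the Dirichlet case the integral vanishes. In the Neumann case, \eqref{eq.P0} gives $\|\hbar D_xv\|^2\leq2a$, so that
\[
\|v(0,\cdot)\|^2\leq2\|v\|\|\partial_xv\|\leq C\sqrt a/\hbar\,.
\]
By \eqref{eq.neumann}, the boundary term is $\OO_\mu(\hbar^{3/2}a^{-1/4})$. This is $\OO_\mu(\hbar^{4/3})$ because $a\geq z_1\hbar^{2/3}$. \qed

\subsection{Proof of Proposition \ref{prop.exist}}
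By \eqref{eq.bilip} and \eqref{eq.gap}, the points $F(a_m,b_n)$ are $c\mu\hbar$-separated. Proposition \ref{prop.necessary} with $N=1$ shows that the circle of radius $\hbar^{5/4}$ about $F(a_m,b_n)$ lies in the resolvent set of $P$ for all $s\in[0,1]$. The circle and the resolvent depend continuously on $s$, so the rank of the Riesz projector is constant.

For $s=0$, we have $P=H_1+\nu H_2$ and $F=a+\nu b$. The rank is then $1$ if $n\geq1$ and $0$ if $n\leq0$. \qed

\subsection{Proof of Theorem \ref{thm.main}}
If $J=0$, the theorem follows from Proposition \ref{prop.iso} and Lemma \ref{lem.decouple}(i). Otherwise, take $s=1$, and choose $K$ and $\mu_0$ valid for all the $A_j$ and both boundary conditions. Since $K$ does not depend on $\mu$, we can fix $\mu<\mu_0$ with
\[
K\mu^3<c_1\,,\qquad\max_j|\omega_{j,1}|\,\mu^3\epsilon<r_1\,.
\]
Put $r_0=L\mu^3\epsilon$ and $r=\frac14\min_j|\omega_{j,1}|\,\mu^3\epsilon$. With $F$ and $c_{2k}$ constructed at $A_j$, define
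\[
F_{j,0}(a,b)=\omega_{j,1}\mu^2F\Big(\frac a{\mu^2},\frac b{\mu^3}\Big)\,,\qquad F_{j,k}(a,b)=\omega_{j,1}\mu^{2-6k}c_{2k}\Big(\frac a{\mu^2},\frac b{\mu^3}\Big)\quad(k\geq1)\,.
\]
Then $\lambda^N_{j,m,n}(h)=\omega_{j,1}\mu^2Z^N_{m,n}$. The expansion \eqref{eq.F0} and the bi-Lipschitz property follow from \eqref{eq.dF} and \eqref{eq.bilip}.

The disks of Proposition \ref{prop.exist} with $n\leq0$ contain no spectrum. By the maximum principle, the bound of Proposition \ref{prop.necessary} also holds inside them. Thus, if the constant in the definition of $\mathcal U_h$ is large enough and $h$ is small,
\[
\|(\mathscr N^j_{h,1}-\lambda)^{-1}\|\leq C_\mu e^{K\mu^3/h}\leq e^{c_1/h}
\]
for all $\lambda\in D\left(0,\frac43r\right)$ outside the open disks of $\mathcal U_h$ with index $j$. By Propositions \ref{prop.necessary} and \ref{prop.exist}, each of these disks that meets $D\left(0,\frac43r\right)$ contains exactly one eigenvalue of $\mathscr N^j_{h,1}$, which is simple.

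For fixed $j$, the centers are $ch$-separated, while the radii are $o(h)$. A chain of at most $J+1$ intersecting disks therefore cannot contain two disks with the same $j$. So each component of $\mathcal U_h$ consists of at most $J$ disks, with distinct indices $j$. Lemma \ref{lem.decouple} and Proposition \ref{prop.iso} now give both the inclusion of the spectrum in $\mathcal U_h$ and the count in each component. \qed

\end{document}
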